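\documentclass[11pt,a4paper,oneside]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\mR}{\mathbf{R}}
\newcommand{\mC}{\mathbf{C}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\br}[1]{\langle #1 \rangle}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mG}{\mathscr{G}}
\newcommand{\mE}{\mathscr{R}}
\newcommand{\mN}{\mathcal{N}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{definition}{Definition}

\numberwithin{equation}{section}

\title[The sharp decay condition in inverse scattering]{Inverse scattering for the magnetic Schr\"odinger operator: the sharp decay condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the decay condition under which the scattering matrix at one positive energy determines the magnetic field and the electric potential in $\mR^n$, $n \geq 2$. For coefficients bounded by $e^{-\omega(\abs{x})}$, where $\omega$ is a regular concave weight, uniqueness holds if and only if $\int_1^{\infty} \omega(r) r^{-2} \,dr = \infty$. This improves the theorem of P\"aiv\"arinta, Salo and Uhlmann \cite{PSU}, which requires exponential decay and $n \geq 3$. Uniqueness is proved by quasianalytic continuation of complex geometrical optics solutions, combined in the plane with Stokes' theorem in the frequency variable. When the integral converges, we construct real radial Schwartz potentials whose scattering matrix is the identity.
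\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

We study the recovery of the coefficients of the magnetic Schr\"odinger operator
\begin{equation*}
H = \sum_{j=1}^n (D_j + A_j)^2 + V, \qquad D_j = -i\,\partial/\partial x_j,
\end{equation*}
from its scattering matrix $\Sigma_{\lambda}$ at a single energy $\lambda > 0$. Here $n \geq 2$, and the potentials $A: \mR^n \to \mR^n$ and $V: \mR^n \to \mR$ are real. The usual hypothesis in this problem is exponential decay. Our aim is to find the slowest decay that still gives uniqueness.

By a \emph{weight} we mean a continuous concave function $\omega$ on $[0,\infty)$, of class $C^1$ on $(0,\infty)$, such that $\omega(0) = 0$ and $r\omega'(r)$ is nondecreasing and tends to infinity. A weight is increasing and subadditive, and $e^{-c\omega(r)}$ decays faster than any power of $r$ for each $c > 0$. We will assume that
\begin{equation} \label{assumption}
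A \text{ is continuous}, \qquad \abs{A(x)} + \abs{\nabla \cdot A(x)} + \abs{V(x)} \leq C e^{-\omega(\abs{x})} \quad \text{a.e.}
\end{equation}
The first theorem recovers $V$ and the magnetic field $dA$, where $A$ is viewed as a $1$-form. The second shows that its hypothesis on $\omega$ cannot be weakened.

\begin{thm} \label{thm:unique}
Let $n \geq 2$, and let $\omega$ be a weight such that
\begin{equation} \label{divergence}
\int_1^{\infty} \frac{\omega(r)}{r^2} \,dr = \infty.
\end{equation}
If two pairs $(A,V)$ and $(A',V')$ satisfy \eqref{assumption} and have the same scattering matrix at one energy $\lambda > 0$, then $dA = dA'$ and $V = V'$.
\end{thm}

\begin{thm} \label{thm:transparent}
Let $n \geq 2$ and $\lambda > 0$, and let $\omega$ be a weight for which the integral in \eqref{divergence} converges. There is a real radial Schwartz function $V \not\equiv 0$ with $\abs{V(x)} \leq e^{-\omega(\abs{x})}$ such that $-\Delta + V$ has scattering matrix $\Sigma_{\lambda} = I$.
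\end{thm}

Exponential decay is the case $\omega(r) = \gamma r$. For $p > 0$ and $r_0$ large, $r/\log^p(r_0+r)$ is a weight, and the theorems say that uniqueness holds for it exactly when $p \leq 1$. In particular, in every dimension $n \geq 2$, uniqueness fails for the decay rates $e^{-\abs{x}^a}$ with $a < 1$.

Let us compare these statements with what was known. For $n \geq 3$, $A = 0$ and compactly supported $V$, uniqueness goes back to \cite{Nachman, Novikov88, Ramm} and rests on the complex geometrical optics solutions of Sylvester and Uhlmann \cite{SU}. Novikov \cite{Novikov94} treated exponentially decaying $V$, and another proof was given by Uhlmann and Vasy \cite{UV}. Exponentially decaying magnetic potentials were handled by Eskin and Ralston \cite{ER} when they have many derivatives. The closest result to Theorem \ref{thm:unique} is that of P\"aiv\"arinta, Salo and Uhlmann \cite{PSU}, where $n \geq 3$ and $A$, $\nabla A$, $V$ decay exponentially. Slower decay has been allowed under structural conditions, such as homogeneous expansions at infinity \cite{WY} or radial symmetry together with analyticity \cite{DN}.

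Less was known in the plane. For $A = 0$, exponentially decaying potentials are determined if one of the two is small (see \cite{Novikov92} and \cite[Theorem 3]{GN}). Without smallness, the quadratic phases of Bukhgeim \cite{Bukhgeim} give uniqueness for compact support, and Guillarmou, Salo and Tzou \cite{GST} extended this to potentials that decay faster than every Gaussian. Magnetic operators on surfaces with Euclidean ends are studied in \cite{PT}. To our knowledge, for $n = 2$ Theorem \ref{thm:unique} is new even when $A = 0$ and $V$ decays exponentially.

Potentials with $\Sigma_{\lambda} = I$ are called transparent. Grinevich and Novikov \cite{GN} found real radial transparent Schwartz potentials in the plane. The classical three-dimensional examples of Newton and Sabatier (see \cite{CS, DN}) decay only like $\abs{x}^{-3/2}$, and we do not know of earlier real rapidly decreasing examples in $\mR^3$. Condition \eqref{divergence} is the one in Ingham's theorem \cite{Ingham}, which settles the linearized problem. Thus the nonlinear problem has the same threshold as its linearization.

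We do not claim that the local regularity in \eqref{assumption} is optimal. In the boundary value problem for $n \geq 3$ it is enough that $A$ be bounded \cite{KU}, and our proof does not cover that case.

The proof of Theorem \ref{thm:unique} follows the plan of \cite{Melrose, UV, PSU}, with new arguments in the last two steps.
\begin{enumerate}
\item[1.] Equality of the scattering matrices gives an integral identity for all solutions of polynomial growth.
\item[2.] Solutions that grow like $e^{-t\nu \cdot x}$ are arranged in families belonging to a Denjoy--Carleman class in $t$. Their derivatives at $t = 0$ have polynomial growth, so the identity holds to infinite order at $t=0$. By \eqref{divergence} it then holds for all $t$.
\item[3.] If $n \geq 3$, one lets $t \to \infty$. If $n = 2$, the identity says that a certain $1$-form in the variables $(t,\nu)$ is closed. Its integral over a large circle therefore vanishes, and this determines the coefficients.
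\end{enumerate}
The planar argument is a bilinear variant of the $\bar{\partial}$ method \cite{Novikov92, GN}, and it needs no assumption about exceptional points. For compactly supported electric potentials, a proof by linear phases that avoids exceptional points was recently given by Feizmohammadi \cite{Fei}. That proof uses unique continuation from outside the support, which is not available here.

Section \ref{sec:prelim} contains Step 1 and the facts we need about quasianalytic classes. Section \ref{sec:cgo} deals with solutions at large complex frequency, Section \ref{sec:quasi} carries out Step 2, and Section \ref{sec:unique} completes the proof of Theorem \ref{thm:unique}. Theorem \ref{thm:transparent} is proved in Section \ref{sec:transparent}, which is independent of Sections \ref{sec:cgo}--\ref{sec:unique}.

\section{Preliminaries} \label{sec:prelim}

\subsection{Notation}

A dilation replaces $\omega(r)$ by $\omega(r/\sqrt{\lambda})$ and does not affect \eqref{divergence}. We therefore take $\lambda = 1$ throughout and write $\Sigma = \Sigma_1$. We use $\hat{f}(\xi) = \int e^{-ix \cdot \xi} f \,dx$, $(u|v) = \int u \bar{v} \,dx$ and $\br{x} = (1+\abs{x}^2)^{1/2}$. The dot product on $\mC^n$ is bilinear. The spaces $L^2_{\delta}$ and $H^s_{\delta}$ consist of those $u$ for which $\br{x}^{\delta} u$ is in $L^2$ and $H^s$, respectively. A function will be called \emph{tempered} if it lies in $H^1_{-N}$ for some $N$.

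We have $H = -\Delta + W$, where
\begin{equation*}
W = 2A \cdot D + \tilde{V}, \qquad \tilde{V} = A^2 + D \cdot A + V.
\end{equation*}
The operator $W$ is symmetric, and its coefficients are $O(e^{-\omega(\abs{x})})$. By elliptic regularity, a solution of $(H-1)u = 0$ in $H^1_{-N}$ lies in $H^2_{-N}$. Objects associated with $(A',V')$ carry a prime, and we set
\begin{equation*}
B(u,u') = ((W-W')u|u').
\end{equation*}

\subsection{Scattering matrix}

The following facts of short range scattering theory hold for all $n \geq 2$; see \cite[Chapter XIV]{H} and the account in \cite[Section 2]{PSU}. The resolvent of $H$ has boundary values $R_{\pm} = (H - 1 \mp i0)^{-1}: L^2_1 \to H^2_{-1}$, which are adjoint to each other. They are related to the free ones by $R_{\pm} f = R^0_{\pm}(f - W R_{\pm} f)$. The scattering solutions are
\begin{equation*}
\mP g = \mP_0 g - R_+ W \mP_0 g, \qquad \mP_0 g(x) = \int_{S^{n-1}} e^{ix \cdot \sigma} g(\sigma) \,d\sigma, \qquad g \in L^2(S^{n-1}).
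\end{equation*}
The scattering matrix is the unitary operator on $L^2(S^{n-1})$ that takes the incoming coefficient of $\mP g$ to its outgoing coefficient, normalized so that $\Sigma = I$ when $W = 0$. Green's formula at infinity \cite[Propositions 2.2 and 2.3]{PSU} gives, with a constant $c_n$,
\begin{equation} \label{pairing}
B(\mP g, \mP' g') = c_n \big[ (\Sigma g|\Sigma' g')_{S^{n-1}} - (g|g')_{S^{n-1}} \big].
\end{equation}

The scattering data will enter only through the following property:
\begin{equation} \label{orth}
\begin{gathered}
B(u,u') = 0 \text{ for all tempered } u, u' \\
\text{such that } (H-1)u = 0 \text{ and } (H'-1)u' = 0.
\end{gathered}
\end{equation}
The first lemma is the polynomial version of the density argument in \cite{UV, PSU}.

\begin{lemma} \label{lemma:orth}
If $\Sigma = \Sigma'$, then \eqref{orth} holds.
\end{lemma}
\begin{proof}
Suppose that $f \in L^2_N$ for all $N$ and that $(f|\mP g) = 0$ for all $g$. We claim that $(f|u) = 0$ for every tempered solution of $(H-1)u = 0$. Put $v = R_- f$ and $f_0 = f - Wv$, so that $v = R^0_- f_0$ and $f_0 \in L^2_N$ for all $N$. Then
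\begin{equation*}
(f_0|\mP_0 g) = (f|\mP_0 g) - (R_- f|W \mP_0 g) = (f|\mP g) = 0.
\end{equation*}
Thus $\hat{f}_0$, all of whose derivatives are in $L^2$, vanishes on the unit sphere. It follows that $\hat{v} = \hat{f}_0/(\abs{\xi}^2-1)$ is smooth and that $v \in H^2_N$ for all $N$. Integration by parts gives $(f|u) = ((H-1)v|u) = 0$, as claimed.

By \eqref{pairing} and unitarity, $B(\mP g,\mP' g') = 0$. The claim with $f = (W-W')\mP' g'$ shows that $B(u,\mP' g') = 0$ for all tempered solutions $u$. The claim for $H'$, with $f = (W-W')u$, now gives \eqref{orth}.
\end{proof}

\begin{lemma} \label{lemma:gauge}
If \eqref{orth} holds and $dA = dA'$, then \eqref{orth} remains true when $(A',V')$ is replaced by $(A,V')$.
\end{lemma}
\begin{proof}
Write $A - A' = \nabla \alpha$. Since $n \geq 2$, the function $\alpha$ has a limit at infinity, which we take to be zero. Then $\alpha$, $\nabla \alpha$ and $\Delta \alpha$ are $O(\br{x}^{-N})$ for all $N$. The operator with coefficients $(A,V')$ is $H'' = e^{-i\alpha} H' e^{i\alpha}$, and its tempered solutions are $u'' = e^{-i\alpha} u'$, where $u'$ is a tempered solution for $H'$. If $u$ is a tempered solution for $H$, then $(e^{i\alpha}-1)u \in H^2_N$ for all $N$, so $((H'-1)(e^{i\alpha}-1)u|u') = 0$. Hence
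\begin{equation*}
((H-H'')u|u'') = -((H'-1)e^{i\alpha}u|u') = -((H'-1)u|u') = B(u,u') = 0. \qedhere
\end{equation*}
\end{proof}

\subsection{Quasianalytic classes}

For $c > 0$ and $j \geq 1$ let
\begin{equation*}
L_j(c) = \sup_{r > 0} \, r e^{-c\omega(r)/j}.
\end{equation*}
We have $L_j(c)/j = \sup_s s e^{-c\omega(js)/j}$, and $\omega(js)/j$ is nonincreasing in $j$ by concavity. Therefore $L_j(c)/j$ is nondecreasing in $j$. In particular $j \leq C L_j(c)$, and
\begin{equation} \label{moments}
(j+r)^j e^{-c\omega(r)} \leq (C L_j(c))^j, \qquad r \geq 0.
\end{equation}
Fix $T > 0$, and let $Z = [0,T] \times (\mR/2\pi\mathbf{Z})$, with variables $(t,\theta)$.

\begin{definition}
For a Banach space $\mathcal{X}$, the class $\mQ(\mathcal{X})$ consists of the smooth maps $F: Z \to \mathcal{X}$ such that for each $l \geq 0$ there are $c, C > 0$ with
\begin{equation*}
\norm{\partial_t^j \partial_{\theta}^l F} \leq (C L_j(c))^j \quad \text{on } Z, \qquad j \geq 1.
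\end{equation*}
\end{definition}

Real analytic maps belong to $\mQ$. The next properties are classical; for (b) compare \cite{Rudin}.

\begin{lemma} \label{lemma:Q}
\begin{enumerate}
\item[(a)] The classes $\mQ$ are preserved by $\partial_t$, by $\partial_{\theta}$, and by bounded real-bilinear maps.
\item[(b)] If $F \in \mQ$ takes invertible values in a Banach algebra, then $F^{-1} \in \mQ$.
\item[(c)] Assume \eqref{divergence}. If $F \in \mQ(\mC)$ and $\partial_t^j F(t_1,\theta_1) = 0$ for all $j \geq 0$, then $F(\,\cdot\,,\theta_1) \equiv 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Stability under $\partial_t$ follows from $L_{j+1}(c)^{j+1} \leq L_1(c/2) L_j(c/2)^j$. For products and inverses it suffices, by the Leibniz rule in $\theta$, to consider $l = 0$. Since $L_j(c)$ decreases with $c$, we may use the same $c$ for two factors. Fix $j$ and put $\Lambda = L_j(c)/j$. As $L_i(c)/i \leq \Lambda$ for $i \leq j$, the Taylor coefficients in $t$ satisfy $\norm{\partial_t^i F}/i! \leq C(C\Lambda)^i$ for $0 \leq i \leq j$, with $C$ independent of $j$. The $j$th coefficient of a product is then at most $C'(j+1)(C\Lambda)^j$. If also $\norm{F^{-1}} \leq C$, the $j$th coefficient of $F^{-1}$ is at most the coefficient of $s^j$ in
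\begin{equation*}
C \Big( 1 - C^2 \sum_{i \geq 1} (C\Lambda s)^i \Big)^{-1},
\end{equation*}
and hence at most $C((1+C^2)C\Lambda)^j$. Since $j!\,\Lambda^j \leq L_j(c)^j$, this proves (a) and (b).

For (c), by the Denjoy--Carleman theorem \cite[Theorem 1.3.8]{H} it is enough to show that $\sum 1/L_j(c) = \infty$. If $j \leq c r\omega'(r)$, then $s e^{-c\omega(s)/j}$ is nonincreasing for $s \geq r$, so that $L_j(c) \leq r$. Consequently
\begin{equation*}
\sum_{j \geq 1} \frac{1}{L_j(c)} = \int_0^{\infty} \#\{ j \,;\, L_j(c) \leq r \} \,\frac{dr}{r^2} \geq c\int_1^{\infty} \frac{\omega'(r)}{r} \,dr - 1.
\end{equation*}
The last integral diverges by \eqref{divergence} and an integration by parts.
\end{proof}

If $\abs{f} \leq Ce^{-\omega(\abs{x})}$, then $t \mapsto \hat{f}(t\xi)$ is in $\mQ(\mC)$ for all $\xi$ and $T$, by \eqref{moments}. Thus, under \eqref{divergence}, the function $\hat{f}$ is determined by its values near the origin.

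\section{Complex geometrical optics solutions} \label{sec:cgo}

Let $t > 0$ and $\nu \in S^{n-1}$, and write $\tau = (1+t^2)^{1/2}$. We have
\begin{equation*}
e^{t\nu \cdot x} (H-1) e^{-t\nu \cdot x} = p(D) + W_{t,\nu},
\end{equation*}
where
\begin{equation*}
p(\xi) = (\xi+it\nu) \cdot (\xi+it\nu) - 1, \qquad W_{t,\nu} = 2A \cdot (D+it\nu) + \tilde{V}.
\end{equation*}
Let $G$ be the Fourier multiplier with the locally integrable symbol $1/p$, and let $K = W_{t,\nu} G$. This section does not use \eqref{divergence}. Its main estimate is the following.

\begin{prop} \label{prop:large}
There are $t_0$ and $C$ such that for $t \geq t_0$ and all $\nu$, the operator $I+K$ is invertible on $L^2_{1/2}$, and $\mG = G(I+K)^{-1}$ satisfies
\begin{equation*}
t \norm{\mG f}_{L^2_{-1/2}} + \norm{\nabla \mG f}_{L^2_{-1/2}} \leq C \norm{f}_{L^2_{1/2}}.
\end{equation*}
\end{prop}

We need some notation for Cauchy transforms. If $\zeta = \mu + i\nu$ with $\mu$ and $\nu$ orthonormal, set
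\begin{equation*}
(\zeta \cdot D)^{-1} f(x) = \frac{i}{2\pi} \int_{\mR^2} \frac{f(x-y_1\mu-y_2\nu)}{y_1+iy_2} \,dy.
\end{equation*}
Let $x_T$ be the projection of $x$ to the span of $\mu$ and $\nu$, and let $x_{\perp} = x - x_T$. If $f = O(\br{x}^{-N})$ for all $N$, then
\begin{equation} \label{cauchy}
\abs{(\zeta \cdot D)^{-1} f(x)} \leq C_N \br{x_T}^{-1} \br{x_{\perp}}^{-N},
\end{equation}
so this function is in $L^{\infty} \cap L^2_{-1/2}$. Put $\phi_{\zeta} = i(\zeta \cdot D)^{-1}(\zeta \cdot A)$. Then
\begin{equation} \label{phi}
\zeta \cdot \nabla \phi_{\zeta} = -\zeta \cdot A, \qquad \zeta \cdot (D+A)(e^{i\phi_{\zeta}} y) = e^{i\phi_{\zeta}} \,\zeta \cdot D y.
\end{equation}
Also $\overline{\phi_{\zeta}} = \phi_{\bar{\zeta}}$, and $\phi_{c\zeta} = \phi_{\zeta}$ when $\abs{c} = 1$. When $n = 2$ we will write
\begin{equation} \label{frame}
\begin{gathered}
\mu = (\cos \theta, \sin \theta), \qquad \nu = (-\sin \theta, \cos \theta), \\
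\zeta_{\pm} = \pm \mu + i\nu = \pm e^{\mp i\theta} (1,\pm i).
\end{gathered}
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Suppose first that $n \geq 3$. Choose $k \perp \nu$ with $\abs{k} = \tau$, and let $\rho = k+it\nu$. Conjugation by $e^{ik \cdot x}$ turns $G$ and $K$ into the operators $G_{\rho}$ and $K_{\rho}$ of \cite[Section 3]{PSU}. Propositions 3.1 and 3.2 of that paper, with $\delta = -1/2$, state that for large $\abs{\rho}$
\begin{equation*}
\norm{\partial^{\alpha} G_{\rho}}_{L^2_{1/2} \to L^2_{-1/2}} \leq C\abs{\rho}^{\abs{\alpha}-1} \quad (\abs{\alpha} \leq 2), \qquad \norm{(I+K_{\rho})^{-1}}_{L^2_{1/2} \to L^2_{1/2}} \leq C.
\end{equation*}
Their hypotheses are that $A$ is continuous and $O(\br{x}^{-1-\varepsilon})$, that $\br{x} \nabla \cdot A$ and $\br{x} V$ are in $L^n$, and that $\br{x} A$ and $\br{x} \tilde{V}$ are in $L^2$. All of these follow from \eqref{assumption}.

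Now let $n = 2$. Put $\ell_{\pm}(\xi) = \zeta_{\pm} \cdot (\xi \mp \tau\mu)$, so that $\abs{\ell_{\pm}} = \abs{\xi \mp \tau\mu}$, and let $\Lambda = \abs{\ell_+}^{-1} + \abs{\ell_-}^{-1}$. Direct computation gives
\begin{gather*}
p = -\ell_+ \ell_- - 2i(\tau-t)\,\nu \cdot \xi, \qquad \abs{\ell_+ \ell_-} \geq 2\tau \abs{\nu \cdot \xi}, \qquad \abs{\ell_+} + \abs{\ell_-} \geq 2\tau, \\
\xi + it\nu = -\tfrac{1}{2} \big[ (\ell_- + \tau - t) \zeta_+ + (\ell_+ + \tau - t) \zeta_- \big].
\end{gather*}
Since $\tau - t \leq 1/(2t)$, we get $p = -\ell_+\ell_-(1+O(t^{-2}))$, and therefore
\begin{equation} \label{symbols}
\frac{1}{p} = O(t^{-1} \Lambda), \qquad \frac{\xi+it\nu}{p} = \frac{\zeta_+}{2\ell_+} + \frac{\zeta_-}{2\ell_-} + O(t^{-2}\Lambda).
\end{equation}
Hardy's inequality in the plane gives $\norm{\abs{\xi-\xi_0}^{-1/2} \hat{f}}_{L^2} \leq C\norm{f}_{L^2_{1/2}}$ for all $\xi_0$. By duality, multipliers whose symbols are bounded by $\Lambda$ map $L^2_{1/2}$ to $L^2_{-1/2}$ with uniformly bounded norms. Hence \eqref{symbols} gives the stated estimate with $G$ in place of $\mG$. It also shows that, in the operator norm on $L^2_{1/2}$,
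\begin{equation*}
K = K_+^t + K_-^t + O(t^{-1}), \qquad K_{\pm}^t = e^{\pm i\tau\mu \cdot x} K_{\pm} e^{\mp i\tau\mu \cdot x},
\end{equation*}
where $K_{\pm} = (\zeta_{\pm} \cdot A)(\zeta_{\pm} \cdot D)^{-1}$.

By \eqref{frame}, the operators $K_{\pm}$ do not depend on $\theta$. They are compact on $L^2_{1/2}$, because $(\zeta_{\pm} \cdot D)^{-1}$ maps this space into $L^2_{-1/2} \cap H^1_{\mathrm{loc}}$ and $A$ decays rapidly. Suppose that $(I+K_{\pm})w = 0$, and let $y = (\zeta_{\pm} \cdot D)^{-1} w$. Then $\zeta_{\pm} \cdot (D+A) y = 0$. By \eqref{phi}, the function $e^{-i\phi_{\zeta_{\pm}}} y \in L^2_{-1/2}$ is holomorphic or antiholomorphic in the plane, so it vanishes. Thus $I+K_{\pm}$ is invertible.

Multiplication by $e^{i\xi \cdot x}$ tends weakly to zero as $\abs{\xi} \to \infty$. By compactness, $\norm{K_+ e^{i\xi \cdot x} K_-} \to 0$. We conclude that
\begin{equation*}
I + K = (I+K_+^t)(I+K_-^t) + o(1)
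\end{equation*}
uniformly in $\theta$, and so $(I+K)^{-1}$ exists and is uniformly bounded for large $t$.
\end{proof}

Let $\rho = k + it\nu$, where $k \in \mR^n$, $k \perp \nu$, $\abs{k} = \tau$ and $t \geq t_0$. The equation $(H-1)\psi = 0$ has the solution
\begin{equation} \label{cgo}
\psi_{\rho} = e^{i\rho \cdot x} m_{\rho}, \qquad m_{\rho} = 1 - e^{-ik \cdot x} \mG \big( e^{ik \cdot x} (2A \cdot \rho + \tilde{V}) \big).
\end{equation}

\begin{lemma} \label{lemma:limit}
Fix $\nu$, and let $t \to \infty$ and $\rho/t \to \zeta$. Suppose that $h_t \to h$ in $L^2_{1/2}$, and that $y \in L^2_{-1/2}$ solves $2\zeta \cdot (D+A) y = h$. Then the functions $y_t = t e^{-ik \cdot x} \mG(e^{ik \cdot x} h_t)$ satisfy
\begin{equation*}
y_t \to y \quad \text{and} \quad t^{-1} \nabla y_t \to 0 \quad \text{in } L^2_{-1/2}.
\end{equation*}
In particular, $m_{\rho} - e^{i\phi_{\zeta}} \to 0$ and $t^{-1} \nabla m_{\rho} \to 0$ in $L^2_{-1/2}$.
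\end{lemma}
\begin{proof}
For $v \in C_c^{\infty}$ we have $v = Gp(D)v$, and hence $\mG(p(D)+W_{t,\nu})v = v$. Take $v = e^{ik \cdot x} z$ with $z \in C_c^{\infty}$, and note that
\begin{equation*}
t^{-1} e^{-ik \cdot x} (p(D)+W_{t,\nu}) (e^{ik \cdot x} z) \to 2\zeta \cdot (D+A) z \quad \text{in } L^2_{1/2}.
\end{equation*}
Proposition \ref{prop:large} gives
\begin{equation*}
\limsup_{t \to \infty} \big( \norm{y_t-z}_{L^2_{-1/2}} + t^{-1} \norm{\nabla y_t}_{L^2_{-1/2}} \big) \leq C\norm{\zeta \cdot (D+A)(y-z)}_{L^2_{1/2}}.
\end{equation*}
If $\chi \in C_c^{\infty}$ equals $1$ near the origin, then $y \nabla(\chi(x/R)) \to 0$ in $L^2_{1/2}$ as $R \to \infty$. By cutting off and mollifying $y$, we can therefore make both the right hand side and $\norm{y-z}_{L^2_{-1/2}}$ arbitrarily small. For the last assertion take $h_t = -(2A \cdot \rho + \tilde{V})/t$ and $y = e^{i\phi_{\zeta}} - 1$.
\end{proof}

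\section{Quasianalytic dependence} \label{sec:quasi}

In this section we connect the solutions \eqref{cgo} to tempered ones. We fix $T \geq t_0$ and let $\nu = \nu(\theta) = (-\sin \theta, \cos \theta, 0, \ldots, 0)$, so that $G$ and $K$ depend on $(t,\theta) \in Z$. For $\varepsilon > 0$, let $X$ and $Y_{\varepsilon}$ be the spaces with norms
\begin{equation*}
\norm{f}_X = \norm{e^{\omega(\abs{x})/2} f}_{L^2}, \qquad \norm{v}_{Y_{\varepsilon}} = \sum_{\abs{\alpha} \leq 1} \norm{e^{-\varepsilon\omega(\abs{x})} \partial^{\alpha} v}_{L^2}.
\end{equation*}
We write $\mathcal{L}$ for spaces of bounded operators. By \eqref{assumption}, $W_{t,\nu}$ is a real analytic family in $\mathcal{L}(Y_{1/2},X)$.

\begin{definition}
A family of functions $u = e^{-t\nu \cdot x} v$, with parameter $(t,\theta) \in Z$, is \emph{admissible in the direction $\nu$} if $v \in \mQ(Y_{\varepsilon})$ for every $\varepsilon > 0$, and if each derivative $\partial_t^j \partial_{\theta}^l v$ is tempered at every point of $Z$. Admissibility in the direction $-\nu$ is defined in the same way, with $u = e^{t\nu \cdot x} v$.
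\end{definition}

Multiplication by $x_j$ maps $Y_{\varepsilon/2}$ to $Y_{\varepsilon}$. It follows from Lemma \ref{lemma:Q} that the admissible families in a given direction form a module over $\mQ(\mC)$ which is stable under $\partial_t$ and $\partial_{\theta}$.

As a first example, let $k: Z \to \mR^n$ be real analytic. If $\delta$ is small and $j \geq 1$, then $\abs{e^{ik \cdot x}} \leq e^{Cj}$ on complex discs of radius $\delta j/(j+\abs{x})$ in the variable $t$. Cauchy's inequalities give
\begin{equation} \label{planewave}
\abs{\partial_t^j \partial_{\theta}^l \partial_x^{\alpha} e^{ik \cdot x}} \leq C_l^{j+1} (j+\abs{x})^j \br{x}^l, \qquad \abs{\alpha} \leq 1.
\end{equation}
By \eqref{moments}, the family $e^{i(k+it\nu) \cdot x}$ is admissible in the direction $\nu$.

To treat $G$ we use the standard expression for Faddeev's Green function (compare \cite{Novikov94, Melrose, UV}). Write $x = x' + x_{\nu} \nu$ with $x' \perp \nu$. For $\xi' \perp \nu$, put $b = (\abs{\xi'}^2-1)^{1/2}$ if $\abs{\xi'} \geq 1$, and $b = -i(1-\abs{\xi'}^2)^{1/2}$ otherwise. Let $E^+$ be the outgoing fundamental solution of $-\Delta-1$. It is radial, and its Fourier transform in $x'$ is $e^{-b\abs{x_{\nu}}}/2b$. Define, for $t \geq 0$,
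\begin{equation} \label{faddeev}
E(x) = E^+(x) - \frac{1}{(2\pi)^{n-1}} \int_{\abs{\xi'} < \tau} e^{i\xi' \cdot x' - b x_{\nu}} \,\frac{d\xi'}{2b}, \qquad g = e^{tx_{\nu}} E.
\end{equation}
Then $p(D) g = \delta_0$. The Fourier transform of $g$ in $x'$ equals
\begin{equation} \label{partial}
\frac{e^{tx_{\nu} - b\abs{x_{\nu}}}}{2b} \quad \text{if } \abs{\xi'} > \tau, \qquad 1_{\{x_{\nu} < 0\}} \,e^{tx_{\nu}} \frac{\sinh(bx_{\nu})}{b} \quad \text{if } \abs{\xi'} < \tau.
\end{equation}
This is bounded in absolute value by $1/\abs{b}$, which is locally integrable in $\xi'$. For $t > 0$ it is integrable in $x_{\nu}$, with Fourier transform $1/p$. Hence $G$ is convolution with $g$, and we take this as the definition of $G$ when $t = 0$.

\begin{lemma} \label{lemma:green}
One has $G \in \mQ(\mathcal{L}(X,Y_{\varepsilon}))$ for every $\varepsilon > 0$. If $w \in \mQ(X)$, then $e^{-t\nu \cdot x} Gw$ is admissible in the direction $\nu$.
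\end{lemma}
\begin{proof}
The bound for \eqref{partial} shows that all translates of $g$, for $(t,\theta) \in Z$, form a bounded set of distributions. By interior elliptic estimates, every $x$-derivative of $g$ is uniformly bounded in $\abs{x} \geq 1$. In $\abs{x} \leq 1$, the function $g$ is the sum of $e^{tx_{\nu}} E^+$ and a smooth function. Changing $\theta$ rotates $g$, and $E^+$ is radial. Therefore
\begin{equation*}
\abs{\partial_{\theta}^l \partial_x^{\alpha} g(x)} \leq C_l (\abs{x}^{1-n} + \br{x}^l), \qquad \abs{\alpha} \leq 1.
\end{equation*}
Polar coordinates in \eqref{faddeev} give $\partial_t g = x_{\nu} g + q$, where
\begin{equation*}
q(x) = -\frac{\tau^{n-3}}{2(2\pi)^{n-1}} \int_{S^{n-1} \cap \nu^{\perp}} e^{i\tau \sigma \cdot x} \,d\sigma.
\end{equation*}
(For $n = 2$ the integral is a sum over two points.) The function $q$ satisfies the bounds \eqref{planewave}. By induction, $\partial_t^j g = x_{\nu}^j g + \sum_{i < j} x_{\nu}^{j-1-i} \partial_t^i q$, and so
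\begin{equation} \label{kernel}
\abs{\partial_t^j \partial_{\theta}^l \partial_x^{\alpha} g(x)} \leq C_l^{j+1} (j+\abs{x})^j (\abs{x}^{1-n} + \br{x}^l), \qquad \abs{\alpha} \leq 1.
\end{equation}

Let $c = \frac{1}{2} \min(\varepsilon,\frac{1}{2})$. By subadditivity of $\omega$ and \eqref{moments},
\begin{equation*}
e^{-\varepsilon\omega(\abs{x})} (j+\abs{x-y})^j e^{-\omega(\abs{y})/2} \leq (CL_j(c))^j e^{-c\omega(\abs{x-y})}.
\end{equation*}
Young's inequality now proves the first assertion. The second follows from Lemma \ref{lemma:Q}(a), since by \eqref{kernel} each derivative of $G$ maps $X$ into some $H^1_{-N}$.
\end{proof}

The next result replaces the analytic Fredholm theorem.

\begin{prop} \label{prop:fredholm}
There are $d \in \mQ(\mC)$ and $N \in \mQ(\mathcal{L}(X))$ such that $(I+K)N = dI$ on $Z$ and $d(T,\theta) \neq 0$ for all $\theta$. If $w \in \mQ(X)$, then $U = e^{-t\nu \cdot x} GNw$ is admissible in the direction $\nu$, and
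\begin{equation*}
(H-1)U = d \,e^{-t\nu \cdot x} w \quad \text{on } Z, \qquad U = d \,e^{-t\nu \cdot x} \mG w \quad \text{for } t = T.
\end{equation*}
\end{prop}
\begin{proof}
By Lemma \ref{lemma:green}, $K \in \mQ(\mathcal{L}(X))$. Since $G$ maps $X$ into $Y_{1/4} \cap H^2_{\mathrm{loc}}$, it is compact as a map into $Y_{1/2}$, and so $K$ is compact on $X$. As $Z$ is compact, there is a finite rank orthogonal projection $\Pi$ on $X$ with $\norm{(I-\Pi)K} \leq 1/2$ on $Z$. Put
\begin{equation*}
S = (I+(I-\Pi)K)^{-1}, \qquad F = \Pi K S, \qquad M = (I+F)|_{\Pi X}.
\end{equation*}
Then $(I+K)S = I+F$. Define $d = \det M$ and $N = S(dI - \mathrm{adj}(M) F)$, where $\mathrm{adj}(M)$ is the adjugate. These belong to $\mQ$ by Lemma \ref{lemma:Q}, and $(I+K)N = d(I+F) - dF = dI$. At a zero of $d$ the operator $I+K$ has a kernel in $X \subset L^2_{1/2}$. This cannot happen for $t = T$, by Proposition \ref{prop:large}. The assertions about $U$ follow from Lemma \ref{lemma:green} and the identity $(p(D)+W_{t,\nu})G = I+K$.
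\end{proof}

Replacing $\theta$ by $\theta+\pi$ gives the same statements in the direction $-\nu$. We can now extend the integral identity.

\begin{prop} \label{prop:continuation}
Assume \eqref{divergence} and \eqref{orth}. Let $u$ and $u'$ be admissible in the directions $\nu$ and $-\nu$, respectively, with $(H-1)u = 0$ and $(H'-1)u' = 0$. Then $B(u,u') = 0$ on all of $Z$.
\end{prop}
\begin{proof}
Write $u = e^{-t\nu \cdot x} v$ and $u' = e^{t\nu \cdot x} v'$. Then
\begin{equation*}
B(u,u') = ((W_{t,\nu} - W'_{t,\nu})v|v'),
\end{equation*}
which belongs to $\mQ(\mC)$. We may differentiate under the integral sign to obtain
\begin{equation*}
\partial_t^j B(u,u') = \sum_{i=0}^j \binom{j}{i} B(\partial_t^i u, \partial_t^{j-i} u').
\end{equation*}
At $t = 0$, the functions $\partial_t^i u$ and $\partial_t^{j-i} u'$ are tempered solutions of the two equations. By \eqref{orth} every term vanishes there, and Lemma \ref{lemma:Q}(c) applies.
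\end{proof}

\section{Uniqueness result} \label{sec:unique}

We now prove Theorem \ref{thm:unique}. By Lemma \ref{lemma:orth}, property \eqref{orth} holds. We first deduce that $dA = dA'$. Lemma \ref{lemma:gauge} then allows us to take $A' = A$ when proving that $V = V'$. From now on $t_0$ is large enough for both operators.

\subsection{The case $n \geq 3$}

Let $\abs{\xi} < 2$, and let $\mu$ and $\nu$ be orthonormal vectors perpendicular to $\xi$. Set
\begin{equation*}
\rho = \tfrac{1}{2}\xi + (\tau^2 - \tfrac{1}{4}\abs{\xi}^2)^{1/2} \mu + it\nu, \qquad \rho' = -\tfrac{1}{2}\xi + (\tau^2 - \tfrac{1}{4}\abs{\xi}^2)^{1/2} \mu - it\nu.
\end{equation*}
These vectors are real analytic in $t$ up to $t = 0$, because $\abs{\xi} < 2$. Choose coordinates in which $\nu = \nu(0)$, and extend $\rho$ and $\rho'$ to $Z$ by rotation. With $k = \operatorname{Re} \rho$, the family
\begin{equation*}
u = d \,e^{i\rho \cdot x} - e^{-t\nu \cdot x} GN W_{t,\nu} e^{ik \cdot x}
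\end{equation*}
is admissible by Proposition \ref{prop:fredholm}. It solves $(H-1)u = 0$ and equals $d\,\psi_{\rho}$ for $t = T$. Construct $u'$ in the same way from $H'$ and $\rho'$. Since $T \geq t_0$ is arbitrary, Proposition \ref{prop:continuation} shows that $B(\psi_{\rho},\psi'_{\rho'}) = 0$ for all $t \geq t_0$. Explicitly,
\begin{equation} \label{identity3}
\int e^{ix \cdot \xi} \big[ (2(A-A') \cdot (D+\rho) + \tilde{V} - \tilde{V}') m_{\rho} \big] \overline{m'_{\rho'}} \,dx = 0.
\end{equation}

The rest of the argument is as in \cite{ER, PSU}. Let $\zeta = \mu + i\nu$ and $\Phi = \phi_{\zeta} - \phi'_{\zeta}$. Divide \eqref{identity3} by $2t$ and use Lemma \ref{lemma:limit}, noting that $\rho/t \to \zeta$ and $\rho'/t \to \bar{\zeta}$. This gives
\begin{equation*}
\int e^{ix \cdot \xi} \,\zeta \cdot (A-A') \,e^{i\Phi} \,dx = 0.
\end{equation*}
By \eqref{phi} we have $\zeta \cdot (A-A')(e^{i\Phi}-1) = i\zeta \cdot \nabla (e^{i\Phi} - 1 - i\Phi)$. The function being differentiated is $O(\br{x_T}^{-2} \br{x_{\perp}}^{-N})$ by \eqref{cauchy}, and $e^{ix \cdot \xi}$ does not depend on $x_T$. Integrating by parts in $x_T$, we may therefore remove the factor $e^{i\Phi}$.

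Doing the same with $-\nu$ in place of $\nu$, we find that the Fourier transform of $A-A'$ is parallel to $\xi$ for $0 < \abs{\xi} < 2$. Its components are quasianalytic along rays, so the same is true for all $\xi \neq 0$. Thus $dA = dA'$.

If $A = A'$, then $\Phi = 0$, and letting $t \to \infty$ in \eqref{identity3} gives $\int e^{ix \cdot \xi} (V-V') \,dx = 0$ for $\abs{\xi} < 2$. By quasianalyticity, $V = V'$.

\subsection{The case $n = 2$}

We use the notation \eqref{frame} and put $\rho_{\pm} = \pm\tau\mu + it\nu$. Uniqueness will follow from this identity.

\begin{prop} \label{prop:circle}
Assume \eqref{divergence} and \eqref{orth}. For $t \geq t_0$ and all $x, y \in \mR^2$,
\begin{equation} \label{circle}
\int_0^{2\pi} \sum_{\pm} \pm \big( \psi'_{\rho_{\pm}}(x) - \psi_{\rho_{\pm}}(x) \big) \overline{\psi_{\bar{\rho}_{\pm}}(y)} \,d\theta = 0.
\end{equation}
\end{prop}

The solutions in \eqref{circle} depend continuously on $\theta$ with values in $H^1_{\mathrm{loc}}$, by Proposition \ref{prop:fredholm}. By elliptic regularity they do so with values in $C^1_{\mathrm{loc}}$. Thus \eqref{circle} makes sense pointwise and may be differentiated once in $x$.

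\begin{proof}
We prove \eqref{circle} at $t = T$. For this value of $t$, write $\mE_{\nu} = e^{-t\nu \cdot x} \mG e^{t\nu \cdot x}$, and define $\mE_{-\nu}$ and $\mE'_{\pm\nu}$ similarly. Fix $f, f' \in C_c^{\infty}(\mR^2)$.

\emph{Step 1.} We construct an admissible family $u$ in the direction $\nu$ such that
\begin{equation*}
(H-1)u = f \quad \text{on } Z, \qquad u = \mE_{\nu} f \quad \text{for } t = T.
\end{equation*}
Let $U$ be given by Proposition \ref{prop:fredholm} with $w = e^{t\nu \cdot x} f$. Then $(H-1)U = d\,f$, and since $f$ does not depend on $t$,
\begin{equation*}
(H-1) \partial_t^j U = (\partial_t^j d) f, \qquad j \geq 0.
\end{equation*}
The function $d$ may have zeros. However, $d(T,\theta) \neq 0$, so by Lemma \ref{lemma:Q}(c) some $\partial_t^j d$ is nonzero at each point of $Z$. By compactness there is $J$ such that
\begin{equation*}
\Theta = \abs{d}^2 + (T-t) \sum_{j=1}^J \abs{\partial_t^j d}^2 > 0 \quad \text{on } Z.
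\end{equation*}
Then $1/\Theta \in \mQ(\mC)$ by Lemma \ref{lemma:Q}(b), and we can take
\begin{equation*}
u = \frac{1}{\Theta} \Big( \bar{d} \,U + (T-t) \sum_{j=1}^J \overline{\partial_t^j d} \;\partial_t^j U \Big).
\end{equation*}
In the same way we obtain $u'$, admissible in the direction $-\nu$, such that $(H'-1)u' = f'$ on $Z$ and $u' = \mE'_{-\nu} f'$ for $t = T$.

\emph{Step 2.} We show that
\begin{equation*}
I(t) = \int_0^{2\pi} B(\partial_{\theta} u, u') \,d\theta
\end{equation*}
vanishes on $[0,T]$. The first derivatives of $u$ and $u'$ in $t$ and $\theta$ are admissible and solve the homogeneous equations. Integrating by parts in $\theta$ and using Proposition \ref{prop:continuation}, we get
\begin{equation*}
\frac{dI}{dt} = \int_0^{2\pi} \big[ B(\partial_{\theta} u, \partial_t u') - B(\partial_t u, \partial_{\theta} u') \big] \,d\theta = 0.
\end{equation*}
At $t = 0$, both $\partial_{\theta} u(0,\theta)$ and $u'(0,\theta) - u'(0,0)$ are tempered solutions of the homogeneous equations. Hence \eqref{orth} gives
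\begin{equation*}
I(0) = \int_0^{2\pi} \partial_{\theta} B(u(0,\theta), u'(0,0)) \,d\theta = 0.
\end{equation*}

\emph{Step 3.} It remains to compute $I(T)$. Let $t = T = \sinh s$. In \eqref{faddeev} substitute $\xi' = \mu \cos z$ and $b = -i\sin z$, where $z$ runs along the polygonal path with vertices $is$, $0$, $\pi$, $\pi - is$. After a translation in $z$ this gives
\begin{equation*}
E(x) = E^+(x) - \frac{i}{4\pi} \int_{\theta+is}^{\theta+\pi-is} e^{i(x_1 \cos z + x_2 \sin z)} \,dz,
\end{equation*}
and therefore
\begin{equation} \label{dE}
\partial_{\theta} E = \frac{i}{4\pi} \big( e^{i\rho_+ \cdot x} - e^{i\rho_- \cdot x} \big).
\end{equation}

Since $I+K$ is invertible on $X$, for $h \in e^{-t\nu \cdot x} X$ the function $\mE_{\nu} h$ is the only solution in $e^{-t\nu \cdot x} Y_{1/2}$ of $v = E * (h - Wv)$. Likewise, for $\rho = \rho_{\pm}$, the function $\psi_{\rho} = e^{i\rho \cdot x} - \mE_{\nu} W e^{i\rho \cdot x}$ is the only solution in that space of $\psi = e^{i\rho \cdot x} - E * (W\psi)$. Subtracting the equations for $\psi'_{\rho}$ and $\psi_{\rho}$ yields
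\begin{equation} \label{difference}
\psi'_{\rho} - \psi_{\rho} = \mE'_{\nu} (W-W') \psi_{\rho}.
\end{equation}
Replacing $\nu$ by $-\nu$ conjugates the symbol $p$, and $W$ is symmetric. It follows from the integral equations that $\mE_{-\nu}$ is the adjoint of $\mE_{\nu}$, and similarly for $H'$. In particular,
\begin{equation*}
(f - Wu|e^{i\bar{\rho} \cdot x}) = (f|\psi_{\bar{\rho}}), \qquad B(\psi_{\rho},u') = (\psi'_{\rho} - \psi_{\rho}|f'),
\end{equation*}
where the second formula uses \eqref{difference}. Differentiating $u = E * (f-Wu)$ and using \eqref{dE}, we get
\begin{equation*}
\partial_{\theta} u = \frac{i}{4\pi} \sum_{\pm} \pm (f|\psi_{\bar{\rho}_{\pm}}) \,e^{i\rho_{\pm} \cdot x} - E * (W \partial_{\theta} u).
\end{equation*}
By uniqueness, $\partial_{\theta} u = \frac{i}{4\pi} \sum_{\pm} \pm (f|\psi_{\bar{\rho}_{\pm}}) \psi_{\rho_{\pm}}$. Altogether,
\begin{equation*}
0 = I(T) = \frac{i}{4\pi} \int_0^{2\pi} \sum_{\pm} \pm (\psi'_{\rho_{\pm}} - \psi_{\rho_{\pm}}|f') \,(f|\psi_{\bar{\rho}_{\pm}}) \,d\theta.
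\end{equation*}
As $f$ and $f'$ are arbitrary, this is \eqref{circle}.
\end{proof}

To recover the magnetic field, set $y = x$ in \eqref{circle}. The exponential factors cancel, leaving
\begin{equation*}
\int_0^{2\pi} \sum_{\pm} \pm (m'_{\rho_{\pm}} - m_{\rho_{\pm}}) \,\overline{m_{\bar{\rho}_{\pm}}} \,d\theta = 0.
\end{equation*}
As $t \to \infty$, Lemma \ref{lemma:limit} shows that the integrand converges in $L^1_{\mathrm{loc}}(\mR^2)$ for each $\theta$. By Proposition \ref{prop:large} it is bounded there uniformly in $\theta$, so we may pass to the limit under the integral. The function $\Phi = \phi'_{\zeta_+} - \phi_{\zeta_+}$ does not depend on $\theta$, and $\phi'_{\zeta_-} - \phi_{\zeta_-} = \bar{\Phi}$. We obtain $e^{i\Phi} = e^{i\bar{\Phi}}$, and taking absolute values shows that $\Phi$ is real. Since $\zeta_+ \cdot \nabla \Phi = \zeta_+ \cdot (A-A')$, it follows that $A - A' = \nabla \Phi$. Thus $dA = dA'$.

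Now let $A = A'$. Apply $D_x$ to \eqref{circle} and then set $y = x$, to get
\begin{equation} \label{circle2}
\int_0^{2\pi} \sum_{\pm} \pm \big[ (D+\rho_{\pm})(m'_{\rho_{\pm}} - m_{\rho_{\pm}}) \big] \,\overline{m_{\bar{\rho}_{\pm}}} \,d\theta = 0.
\end{equation}
Let $\rho = \rho_{\pm}$ and $\zeta = \zeta_{\pm}$. By \eqref{difference}, the function $t(m'_{\rho} - m_{\rho})$ is the $y_t$ of Lemma \ref{lemma:limit} for $H'$, with $h_t = (V-V')m_{\rho}$. Here $h = (V-V')e^{i\phi_{\zeta}}$, so by \eqref{phi} the lemma gives
\begin{equation*}
(D+\rho)(m'_{\rho} - m_{\rho}) \to \tfrac{1}{2} \zeta \,e^{i\phi_{\zeta}} (\zeta \cdot D)^{-1}(V-V') \quad \text{in } L^2_{-1/2}.
\end{equation*}
The bounds are again uniform in $\theta$, and $\zeta_{\pm} (\zeta_{\pm} \cdot D)^{-1}$ does not depend on $\theta$. The limit of \eqref{circle2} is therefore
\begin{equation*}
\zeta_+ (\zeta_+ \cdot D)^{-1}(V-V') - \zeta_- (\zeta_- \cdot D)^{-1}(V-V') = 0.
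\end{equation*}
The vectors $\zeta_+$ and $\zeta_-$ are linearly independent, so $(\zeta_+ \cdot D)^{-1}(V-V') = 0$ and $V = V'$. Theorem \ref{thm:unique} is proved.

\section{Nonuniqueness result} \label{sec:transparent}

In this section $A = 0$, the potential $V$ is radial, and the integral in \eqref{divergence} converges. We will construct a function $V + \mN(V)$ whose linearized scattering data vanish exactly when $V$ is transparent. Such a Born potential was introduced for the radial Calder\'on problem in \cite{DMMN, MMS}. What we need in addition is that the nonlinear map $\mN$ loses no decay at infinity. A transparent potential is then found by a contraction argument.

Put $\Omega(r) = \omega(r) + r^{3/4}$. This function is concave and subadditive, and $\int_1^{\infty} \Omega(r) r^{-2} \,dr < \infty$. Let $\mathcal{V}$ be the Banach space of real continuous radial functions on $\mR^n$ for which
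\begin{equation*}
\norm{V} = \sup_{r \geq 0} e^{\Omega(r)} \abs{V(r)} < \infty.
\end{equation*}

\subsection{Partial waves}

Let $\kappa = l + (n-2)/2$ with $l = 0,1,2,\ldots$, and let $J_{\kappa}$ and $Y_{\kappa}$ be the Bessel functions. The regular solutions of $(-\Delta+V-1)u = 0$ with angular momentum $l$ are the products of $r^{1-n/2} y_{\kappa}(r)$ with spherical harmonics of degree $l$. Here $y_{\kappa} = O(r^{\kappa})$ as $r \to 0$, and
\begin{equation} \label{volterra}
y_{\kappa}(r) = J_{\kappa}(r) + \int_0^r S_{\kappa}(r,a) V(a) y_{\kappa}(a) \,a \,da,
\end{equation}
with $S_{\kappa}(r,a) = \frac{\pi}{2} (Y_{\kappa}(r) J_{\kappa}(a) - J_{\kappa}(r) Y_{\kappa}(a))$. As $r \to \infty$, the coefficient of $Y_{\kappa}(r)$ in \eqref{volterra} tends to $\frac{\pi}{2} \int_0^{\infty} V J_{\kappa} y_{\kappa} \,r \,dr$. If this number is zero, then $y_{\kappa}$ is asymptotic to a multiple of $J_{\kappa}$, and $\Sigma$ is the identity on harmonics of degree $l$. Thus $V$ is transparent provided that
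\begin{equation} \label{criterion}
\int_0^{\infty} V(r) J_{\kappa}(r) y_{\kappa}(r) \,r \,dr = 0, \qquad l = 0,1,2,\ldots.
\end{equation}

We use two product formulas whose kernels do not depend on $\kappa$. Write
\begin{equation*}
\Gamma(r,s;a,b) = J_0 \Big( \sqrt{(rs-ab) \big( \tfrac{r}{s} + \tfrac{s}{r} - \tfrac{a}{b} - \tfrac{b}{a} \big)} \,\Big).
\end{equation*}

\begin{lemma} \label{lemma:product}
Let $\kappa \geq 0$. For $0 < b \leq a \leq r$,
\begin{equation} \label{product1}
S_{\kappa}(r,a) J_{\kappa}(b) = \frac{1}{2} \int_{ab/r}^{rb/a} \Gamma(r,s;a,b) J_{\kappa}(s) \,\frac{ds}{s},
\end{equation}
and $\abs{\Gamma} \leq 1$ in the range of integration. For $0 < s \leq r$,
\begin{equation} \label{product2}
J_{\kappa}(r) J_{\kappa}(s) = J_{\kappa}(\sqrt{rs})^2 - \frac{(r-s)^2}{rs} \int_0^{\sqrt{rs}} \frac{J_1(w)}{w} J_{\kappa}(a)^2 \,a \,da,
\end{equation}
where $w = (r-s)(1-a^2/rs)^{1/2}$.
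\end{lemma}
\begin{proof}
The product of two solutions of Bessel's equation of order $\kappa$, in the variables $r$ and $s$, satisfies
\begin{equation} \label{wave}
\big( (r\partial_r)^2 + r^2 - (s\partial_s)^2 - s^2 \big) F = 0.
\end{equation}
In the characteristic variables $\alpha = rs$ and $\beta = r/s + s/r$, this equation reads $4F_{\alpha\beta} + F = 0$. It follows that $\Gamma(\,\cdot\,,\,\cdot\,;a,b)$ solves \eqref{wave} and equals $1$ on the two characteristics through $(a,b)$. So $\Gamma$ is the Riemann function of \eqref{wave}, which is formally self-adjoint in the variables $\log r$ and $\log s$.

For fixed $r$, the function $\Psi(a,b) = S_{\kappa}(r,a) J_{\kappa}(b)$ solves \eqref{wave} in $(a,b)$. On the line $a = r$ it has the Cauchy data $\Psi = 0$ and $a\partial_a \Psi = -J_{\kappa}(b)$. Riemann's formula for the Cauchy problem is \eqref{product1}. In the range of integration we have $rs \geq ab$ and $r/s \geq a/b \geq 1$, so the argument of $J_0$ is real and $\abs{\Gamma} \leq 1$.

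Next let $F = J_{\kappa}(r) J_{\kappa}(s)$. This is $\alpha^{\kappa}$ times an entire function of $\alpha^2$ and $\alpha\beta = r^2+s^2$. Hence $F(0,\beta)$ is constant, and $F(\alpha,2) = J_{\kappa}(\sqrt{\alpha})^2$. The solution of this Goursat problem is
\begin{equation*}
F(\alpha,\beta) = F(\alpha,2) - \int_0^{\alpha} \partial_{\alpha'} \Big[ J_0 \big( \sqrt{(\alpha-\alpha')(\beta-2)} \,\big) \Big] F(\alpha',2) \,d\alpha'.
\end{equation*}
The substitution $\alpha' = a^2$ gives \eqref{product2}.
\end{proof}

\begin{prop} \label{prop:born}
To each $V$ in a small ball about $0$ in $\mathcal{V}$ one can associate a real radial function $\mN(V)$ such that, for all $l$,
\begin{equation} \label{born}
\int_0^{\infty} V J_{\kappa} y_{\kappa} \,r \,dr = \int_0^{\infty} (V + \mN(V)) J_{\kappa}^2 \,r \,dr.
\end{equation}
One has $\mN(0) = 0$ and
\begin{equation} \label{lipschitz}
\abs{\mN(V_1)(r) - \mN(V_2)(r)} \leq C (\norm{V_1} + \norm{V_2}) \norm{V_1-V_2} \big( 1 + \log_+ \tfrac{1}{r} \big) e^{-\Omega(r)}.
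\end{equation}
\end{prop}
\begin{proof}
As in the Newton--Sabatier theory \cite{CS}, we represent the regular solutions by a transformation operator,
\begin{equation} \label{transformation}
y_{\kappa}(r) = J_{\kappa}(r) + \int_0^r M(r,s) J_{\kappa}(s) \,\frac{ds}{s}.
\end{equation}
We look for $M$ in the space of real measurable kernels on $\{0 < s \leq r\}$ with norm $\norm{M} = \sup \abs{M(r,s)}/\min(1,rs)$. By \eqref{product1} and Fubini's theorem, \eqref{transformation} solves \eqref{volterra} for every $\kappa$ provided that
\begin{multline} \label{Meq}
M(r,s) = \frac{1}{2} \int_0^{\sqrt{rs}} \Gamma(r,s;a,a) V(a) \,a \,da \\
+ \frac{1}{2} \iint \Gamma(r,s;a,b) V(a) M(a,b) \,\frac{db}{b} \,a \,da.
\end{multline}
The double integral is over the set where $0 < b \leq a$, $ab \leq rs$ and $a/b \leq r/s$. We have $\abs{\Gamma} \leq 1$ in both integrals, and
\begin{equation*}
\int_0^{\min(a,rs/a)} \abs{M(a,b)} \,\frac{db}{b} \leq \norm{M} \min(a^2,rs) \leq \norm{M} \br{a}^2 \min(1,rs).
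\end{equation*}
The two terms in \eqref{Meq} thus have norms at most $C\norm{V}$ and $C\norm{V}\norm{M}$. For small $V$ a Neumann series gives a solution $M = M[V]$, with $M[0] = 0$ and $\norm{M[V_1] - M[V_2]} \leq C\norm{V_1-V_2}$.

Insert \eqref{transformation} in the left hand side of \eqref{born} and apply \eqref{product2}. In the term containing $J_{\kappa}(\sqrt{rs})^2$, substitute $s = a^2/r$. We obtain \eqref{born} with
\begin{align*}
\mN(V)(a) &= \int_a^{\infty} V(r) \tilde{M}(r,a) \,r \,dr, \\
\tilde{M}(r,a) &= \frac{2}{a^2} M(r,a^2/r) - \int_{a^2/r}^r \frac{(r-s)^2}{rs} \frac{J_1(w)}{w} M(r,s) \,\frac{ds}{s}.
\end{align*}
The changes in the order of integration are justified by $\abs{J_{\kappa}} \leq 1$ and the following bounds. In the last integral we have $rs \geq a^2$, $r-s \leq 2(r-a)$ and $\abs{J_1(w)/w} \leq 1/2$. Therefore
\begin{equation*}
\abs{\tilde{M}(r,a)} \leq C\norm{M} \br{a}^{-2} \big( 1 + (r-a)^2 \log(r/a) \big).
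\end{equation*}
For $a \leq 1$ this gives $\abs{\mN(V)(a)} \leq C\norm{V}\norm{M}(1+\log(1/a))$. For $a \geq 1$ put $r = a + a^{1/4} z$. Then $(r-a)^2 \log(r/a) \leq z^3$ and $r \leq a(1+z)$, while
\begin{equation*}
\Omega(r) - \Omega(a) \geq r^{3/4} - a^{3/4} \geq c\min(z,z^{3/4}).
\end{equation*}
Consequently
\begin{equation*}
\abs{\mN(V)(a)} \leq C\norm{V}\norm{M} \,a^{-3/4} e^{-\Omega(a)} \int_0^{\infty} (1+z^3)(1+z) e^{-c\min(z,z^{3/4})} \,dz.
\end{equation*}
These estimates hold for the expression defining $\mN$ as a bilinear function of $V$ and $M$. Together with the Lipschitz bound for $M[V]$, they imply \eqref{lipschitz}.
\end{proof}

\subsection{Construction of the potential}

\begin{proof}[Proof of Theorem \ref{thm:transparent}]
The function $\Omega(r)/r$ is nonincreasing, and $\Omega(r)/r^2$ is integrable at infinity. Ingham's construction \cite{Ingham} therefore gives real functions on the line, with integral $1$ and arbitrarily small support, whose Fourier transforms are $O(e^{-2\Omega(\abs{x})})$. We take a tensor product, use the subadditivity of $\Omega$, and average over rotations. This yields a real radial $\eta \in C_c^{\infty}(\{\abs{\xi} < 1\})$ with $\int \eta = 1$ and $\abs{\hat{\eta}(x)} \leq Ce^{-2\Omega(\abs{x})}$.

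Define real radial functions $\chi$ and $V_0$ on $\mR^n$ by
\begin{equation*}
\hat{\chi} = \eta * 1_{\{\abs{\xi} < 3\}}, \qquad \hat{V}_0 = \eta * 1_{\{5 < \abs{\xi} < 6\}}.
\end{equation*}
Both are $O(e^{-2\Omega(\abs{x})})$. We have $\hat{\chi} = 1$ for $\abs{\xi} \leq 2$ and $\hat{\chi} = 0$ for $\abs{\xi} \geq 4$. The function $\hat{V}_0$ vanishes for $\abs{\xi} \leq 4$ but is not identically zero. By subadditivity,
\begin{equation*}
\int_{\mR^n} \abs{\chi(x-y)} \big( 1 + \log_+ \tfrac{1}{\abs{y}} \big) e^{-\Omega(\abs{y})} \,dy \leq Ce^{-\Omega(\abs{x})}.
\end{equation*}
It now follows from \eqref{lipschitz} that for small $\varepsilon > 0$ the map
\begin{equation*}
V \mapsto \varepsilon V_0 - \chi * \mN(V)
\end{equation*}
is a contraction of the ball $\norm{V} \leq 2\varepsilon\norm{V_0}$ in $\mathcal{V}$. Let $V$ be its fixed point.

Since $\hat{V} = \varepsilon \hat{V}_0$ for $\abs{\xi} \geq 4$, we have $V \not\equiv 0$. The function $\hat{V}$ is smooth and compactly supported, so $V$ is a Schwartz function. Moreover $\abs{V} \leq C\varepsilon e^{-\omega(\abs{x})}$, and $\varepsilon$ can be taken as small as we please.

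The function $U = V + \mN(V)$ is integrable on $\mR^n$, and its Fourier transform
\begin{equation*}
\hat{U} = \varepsilon \hat{V}_0 + (1-\hat{\chi}) \widehat{\mN(V)}
\end{equation*}
vanishes for $\abs{\xi} \leq 2$. Hence, for every $g \in L^2(S^{n-1})$,
\begin{equation*}
\int_{\mR^n} U \abs{\mP_0 g}^2 \,dx = \iint \hat{U}(\sigma'-\sigma) g(\sigma) \overline{g(\sigma')} \,d\sigma \,d\sigma' = 0.
\end{equation*}
If $g$ is a spherical harmonic of degree $l$, then $\mP_0 g$ is a nonzero multiple of $r^{1-n/2} J_{\kappa}(r) g$. Thus $\int_0^{\infty} U J_{\kappa}^2 \,r \,dr = 0$ for all $l$. By \eqref{born} the criterion \eqref{criterion} is satisfied, and $\Sigma = I$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bukhgeim}
A.~L. Bukhgeim, \emph{Recovering a potential from Cauchy data in the two-dimensional case}, J. Inverse Ill-Posed Probl. \textbf{16} (2008), 19--33.

\bibitem{CS}
K.~Chadan and P.~C. Sabatier, \emph{Inverse problems in quantum scattering theory}, 2nd ed., Springer, 1989.

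\bibitem{DMMN}
T.~Daud\'e, F.~Maci\`a, C.~Mero\~no, and F.~Nicoleau, \emph{Stable factorization of the Calder\'on problem via the Born approximation}, arXiv:2402.06321.

\bibitem{DN}
T.~Daud\'e and F.~Nicoleau, \emph{Local inverse scattering at a fixed energy for radial Schr\"odinger operators and localization of the Regge poles}, Ann. Henri Poincar\'e \textbf{17} (2016), 2849--2904.

\bibitem{ER}
G.~Eskin and J.~Ralston, \emph{Inverse scattering problem for the Schr\"odinger equation with magnetic potential at a fixed energy}, Comm. Math. Phys. \textbf{173} (1995), 199--224.

\bibitem{Fei}
A.~Feizmohammadi, \emph{The planar Calder\'on problem for $L^p$ potentials}, arXiv:2609.28047.

\bibitem{GN}
P.~G. Grinevich and R.~G. Novikov, \emph{Transparent potentials at fixed energy in dimension two. Fixed-energy dispersion relations for the fast decaying potentials}, Comm. Math. Phys. \textbf{174} (1995), 409--446.

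\bibitem{GST}
C.~Guillarmou, M.~Salo, and L.~Tzou, \emph{Inverse scattering at fixed energy on surfaces with Euclidean ends}, Comm. Math. Phys. \textbf{303} (2011), 761--784.

\bibitem{H}
L.~H\"ormander, \emph{The analysis of linear partial differential operators}, vols. I--II, Springer, 1983.

\bibitem{Ingham}
A.~E. Ingham, \emph{A note on Fourier transforms}, J. London Math. Soc. \textbf{9} (1934), 29--32.

\bibitem{KU}
K.~Krupchyk and G.~Uhlmann, \emph{Uniqueness in an inverse boundary problem for a magnetic Schr\"odinger operator with a bounded magnetic potential}, Comm. Math. Phys. \textbf{327} (2014), 993--1009.

\bibitem{MMS}
F.~Maci\`a, C.~Mero\~no, and D.~S\'anchez-Mendoza, \emph{The Born approximation for the fixed energy Calder\'on problem}, arXiv:2501.05889.

\bibitem{Melrose}
R.~B. Melrose, \emph{Geometric scattering theory}, Cambridge University Press, 1995.

\bibitem{Nachman}
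A.~Nachman, \emph{Reconstructions from boundary measurements}, Ann. of Math. \textbf{128} (1988), 531--576.

\bibitem{Novikov88}
R.~G. Novikov, \emph{A multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$}, Funct. Anal. Appl. \textbf{22} (1988), 263--272.

\bibitem{Novikov92}
R.~G. Novikov, \emph{The inverse scattering problem on a fixed energy level for the two-dimensional Schr\"odinger operator}, J. Funct. Anal. \textbf{103} (1992), 409--463.

\bibitem{Novikov94}
R.~G. Novikov, \emph{The inverse scattering problem at fixed energy for the three-dimensional Schr\"odinger equation with an exponentially decreasing potential}, Comm. Math. Phys. \textbf{161} (1994), 569--595.

\bibitem{PSU}
L.~P\"aiv\"arinta, M.~Salo, and G.~Uhlmann, \emph{Inverse scattering for the magnetic Schr\"odinger operator}, J. Funct. Anal. \textbf{259} (2010), 1771--1798. Numbering as in arXiv:0908.3977.

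\bibitem{PT}
V.~Pohjola and L.~Tzou, \emph{Inverse scattering for the magnetic Schr\"odinger operator on surfaces with Euclidean ends}, arXiv:1603.02402.

\bibitem{Ramm}
A.~G. Ramm, \emph{Recovery of the potential from fixed energy scattering data}, Inverse Problems \textbf{4} (1988), 877--886.

\bibitem{Rudin}
W.~Rudin, \emph{Division in algebras of infinitely differentiable functions}, J. Math. Mech. \textbf{11} (1962), 797--809.

\bibitem{SU}
J.~Sylvester and G.~Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. \textbf{125} (1987), 153--169.

\bibitem{UV}
G.~Uhlmann and A.~Vasy, \emph{Fixed energy inverse problem for exponentially decreasing potentials}, Methods Appl. Anal. \textbf{9} (2002), 239--248.

\bibitem{WY}
R.~Weder and D.~Yafaev, \emph{On inverse scattering at a fixed energy for potentials with a regular behaviour at infinity}, Inverse Problems \textbf{21} (2005), 1937--1952.

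\end{thebibliography}

\end{document}
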